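\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\CC}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mc}{\mathcal}
\newcommand{\ol}{\overline}
\newcommand{\e}{\varepsilon}
\newcommand{\db}{\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{center}
{\Large\bf Semiclassical limit for the defocusing\\ Davey--Stewartson II equation.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the defocusing Davey--Stewartson II equation with initial data
$Ae^{iS/\e}$ as $\e\to0$. For every time, in particular after wave breaking, we
prove that the mass density, the momentum density and the mean field have weak
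limits. The limit mass density is the Laplacian of the energy of an explicit
convex equilibrium problem. This is a Lax--Levermore theorem in two space
dimensions. It requires no analyticity, symmetry or smallness of the data.

We also find the limit of the direct scattering problem for all values of the
spectral parameter, and we justify the WKB approximation of Assainova, Klein,
McLaughlin and Miller. One lemma carries over to a $\db$-system a device which
E.~A.~Rakhmanov, following H.~Stahl, used for systems of complex orthogonality
relations.

Bibliography: 24 items.
\end{abstract}

\section{Introduction.}

\subsection{Statement of the main theorem.}

We write points and vectors of the plane as complex numbers, so that
$\nabla=2\db$ and $a\cdot b=\Re a\bar b$. Integrals without an indicated domain
are taken over $\CC$ with respect to the Lebesgue measure $m$. Let
$$
\mc Ch(z)=\frac1\pi\int\frac{h(\zeta)}{z-\zeta}\,dm(\zeta),\qquad
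\mc B=\partial\,\mc C
$$
be the Cauchy and Beurling transforms. Recall that $\db\,\mc Ch=h$, and that
$\mc B$ is unitary in $L^2$ and bounded in $L^p$, $1<p<\infty$; see \cite{AIM}.

The semiclassical Cauchy problem for the \emph{defocusing Davey--Stewartson II
equation} is
\begin{gather}
i\e q_t+2\e^2(\partial^2+\db^2)q+(g+\bar g)q=0,\qquad g=-\mc B(|q|^2),
\label{DS}\\
q(z,0)=A(z)e^{iS(z)/\e}.\label{data}
\end{gather}
For $A\in L^2$ and $\e>0$ it has a unique solution
$q_\e\in C(\R,L^2)\cap L^4(\CC\times\R)$ \cite{NRT}. Computations \cite{KRo}
show that for small $\e$ smooth data develop regions of rapid oscillations. The
problem is to find the limit as $\e\to0$ for all $t$, including these regions.

In one space dimension problems of this kind were solved by P.~Lax and
C.~D.~Levermore \cite{LL} for the KdV equation and by S.~Jin, Levermore and
D.~McLaughlin \cite{JLM} for the defocusing Schr\"odinger equation. The study of
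\eqref{DS}--\eqref{data} by inverse scattering was begun by O.~Assainova,
C.~Klein, K.~McLaughlin and P.~Miller \cite{AKMM}, whose results concern the
direct transform; we describe them in section 1.2. We know of no earlier theorem
on the limit after breaking.

\begin{definition}
A pair $(A,\Sigma)$ of real functions is \emph{admissible} if $A\ge0$, the
function $\Sigma$ is locally Lipschitz, $(1+|z|)A\in L^1\cap L^\infty$ and
$A\nabla\Sigma\in L^1$.
\end{definition}

Adding a real quadratic polynomial to $\Sigma$ preserves admissibility. Put
$$
L(A,s)=\frac12\int_0^s\Bigl(\sqrt{y^2+4A^2}-y\Bigr)\,dy,\qquad s\ge0,
$$
and note that $0\le\partial L/\partial s\le A$. For a real function $v$ with
$\nabla v\in L^2$ we define its energy in the external field $\Sigma$, and the
equilibrium energy, by
\begin{equation}\label{E}
E_\Sigma(v)=\int\Bigl(|\nabla v|^2+L\bigl(A,|\nabla\Sigma-2\nabla v|\bigr)\Bigr),
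\qquad \mc E[\Sigma]=\inf_v E_\Sigma(v).
\end{equation}

\begin{lemma}\label{lem1}
For an admissible pair the infimum in \eqref{E} is attained, and the minimizer
is unique up to a constant. It has a continuous representative $v_\Sigma$
vanishing at infinity.
\end{lemma}

The lemma is proved in section 3.2. Below, weak convergence of measures is
tested against bounded continuous functions, and derivatives of $\mc E$ are
distributional. Our main result is the following.

\begin{thm}\label{thm1}
Let $(A,S)$ be admissible and $t\ne0$. As $\e\to0$, the measures
$|q_\e(x,t)|^2\,dm(x)$ converge weakly to
\begin{equation}\label{rho}
\rho_t=\frac1{2\pi}\,\Delta_x\,
\mc E\Bigl[S(z)+\frac{\Re(z-x)^2}{4t}\Bigr],\qquad x\in\CC.
\end{equation}
The measure $\rho_t$ has mass $\int A^2$ and tends weakly to $A^2dm$ as $t\to0$.
The functions $g_\e(\cdot,t)$ and $\e\bar q_\e\nabla q_\e(\cdot,t)$ converge in
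the sense of distributions. If $A$ vanishes outside a disc of radius $d$, then
\begin{equation}\label{bound}
|q_\e(x,t)|\le\frac d{2|t|}\qquad\text{for all } x \text{ and } \e.
\end{equation}
\end{thm}

The momentum density is $-i\e(\bar q\nabla q-\frac12\nabla|q|^2)$, so it
converges too. Its limit can be read from \eqref{M} below.

\subsection{Remarks. Further results.}

\subsubsection{The direct scattering problem.}
For $Q\in L^1\cap L^\infty$ let $(\psi_1,\psi_2)$ be the solution, continuous on
the sphere, of the Dirac system
\begin{equation}\label{Dirac}
2\e\db\psi_1=Q\psi_2,\qquad 2\e\partial\psi_2=\bar Q\psi_1,
\end{equation}
with the value $(1,0)$ at infinity (see lemma \ref{lem2}). The
\emph{reflection coefficient} of a potential $q$ is
\begin{equation}\label{R}
R(k)=r\bigl[e^{-2i\Im(kz)/\e}q\bigr],\quad k\in\CC,\qquad\text{where}\quad
r[Q]=\frac1{\pi\e}\int Q\,\ol{\psi_1}.
\end{equation}
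Thus the spectral parameter only changes the phase: for the data \eqref{data} we
have $Q=Ae^{i\Sigma/\e}$ with $\Sigma=S-2\Im(kz)$.

Let $Q=Ae^{i\Sigma/\e}$ with any admissible pair. We shall see that $\psi_1$ has
no zeros. Write $\psi_1=\exp(\varphi_\e/\e)$, where $\varphi_\e$ is continuous
and $\varphi_\e(\infty)=0$.

\begin{definition}
A function $\varphi=\frac12\mc C\alpha$ with $|\alpha|\le A$ is an
\emph{equilibrium potential} for $(A,\Sigma)$, and $\alpha$ is an
\emph{equilibrium density}, if the functions
\begin{equation}\label{ab}
\alpha=2\db\varphi,\qquad
\beta=2\partial\varphi-2i\partial\Sigma=\mc B\alpha-2i\partial\Sigma
\end{equation}
satisfy almost everywhere
\begin{equation}\label{eq}
\alpha=A^2/\beta\quad\text{where } |\beta|>A,\qquad
\alpha=\bar\beta\quad\text{where } |\beta|\le A.
\end{equation}
\end{definition}

\begin{thm}\label{thm2}
{\rm(i)} Let $(A,\Sigma)$ be admissible. Then $\Im\varphi_\e\to v_\Sigma$
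uniformly in $\CC$. The family $\varphi_\e$ is relatively compact in the uniform
norm, and all its limits as $\e\to0$ are equilibrium potentials.

{\rm(ii)} For admissible data \eqref{data} the measures $|R_\e(k)|^2dm(k)$
converge weakly to the measure
$\frac1{2\pi}\Delta_k\,\mc E[S-2\Im(kz)]$, whose mass is $\int A^2$.
\end{thm}

\subsubsection{The eikonal equation.}
The WKB method of \cite{AKMM} starts from the complex eikonal equation
\begin{equation}\label{eik}
\alpha\beta=A^2,
\end{equation}
written there for the function $kz+\varphi-iS/2$. It is proved in \cite{AKMM}
that this equation has a global solution for large $|k|$. For small $|k|$ smooth
solutions break down, and the rigorous analysis of \eqref{Dirac} in that paper
is confined to real radial potentials at $k=0$. The next theorem holds for all
$k$.

\begin{thm}\label{thm3}
Let $(A,\Sigma)$ be admissible and $\Sigma\in C^1$.

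{\rm(i)} If $A$ is continuous at almost every point, then every limit of
$\varphi_\e$ satisfies \eqref{eik} and $|\alpha|\le A\le|\beta|$ almost
everywhere.

{\rm(ii)} Let $\Sigma$ be harmonic. Let $A$ be positive and continuous in $G$
and zero outside $G$, where $G$ is $\CC$ or a bounded Jordan domain. Then there
is an equilibrium potential whose real part is everywhere the smallest, and
$\varphi_\e$ converges to it uniformly.
\end{thm}

Part (ii) applies, for every $k$, to real data such as a Gaussian or the
characteristic function of a disc.

\subsubsection{Strong asymptotics.}
The accuracy of the WKB approximation for large $|k|$ was conjectured in
\cite{AKMM} on numerical evidence; see also \cite{KMS}. The limit $k\to\infty$
for a fixed potential is treated in \cite{KSS}. We prove that the approximation
is accurate for a regular solution of \eqref{eik} as soon as the necessary
inequality $|\beta|\ge A$ holds with a margin.

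\begin{thm}\label{thm4}
Let $(A,\Sigma)$ be admissible, with $A$ a Schwartz function. Let
$\varphi=\frac12\mc C\alpha$ solve \eqref{eik}, where $\beta\in C^2$ is bounded
together with its first and second derivatives and $\inf(|\beta|-A)>0$. Put
$\gamma=A/\beta$. Then there is a solution $\sigma$ of
$\db\sigma+\gamma^2\partial\sigma=-\gamma\,\partial\gamma$, $\sigma(\infty)=0$,
such that, uniformly in $\CC$,
$$
e^{-\varphi/\e}\psi_1=e^\sigma+O(\e),\qquad
e^{-(\varphi-i\Sigma)/\e}\psi_2=\gamma e^\sigma+O(\e).
$$
Moreover, $r[Ae^{i\Sigma/\e}]=O(\e)$.
\end{thm}

Let $\Sigma=S-2\Im(kz)$, where $\nabla S$ and all its derivatives are bounded.
Then such a solution $\varphi$ exists for large $|k|$, because the map
$\alpha\mapsto A^2/(2k-2i\partial S+\mc B\alpha)$ is a contraction of the unit
ball of $H^4$.

\subsubsection{An example.}
Let $A=A_0\mathbf 1_D$, where $D=\{|z|<d\}$, and let $S=0$. Since
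$\mc B\mathbf 1_D=0$ in $D$, an equilibrium density is $2\bar k\,\mathbf 1_D$
for $|k|\le A_0/2$ and $(A_0^2/2k)\mathbf 1_D$ for other $k$. By \eqref{limR}
below, $|R_\e|^2$ tends weakly to the function equal to $4d^2$ in the disc
$|k|<A_0/2$ and to zero outside it.

Now take the same $A$ and $S=-\Re z^2/(4t_*)$. The linear flow would focus all
the mass at one point at time $t_*$. By lemma \ref{lem4} and the above, the
measure $\rho_{t_*}$ has density $d^2/(4t_*^2)$ in the disc $|x|<2A_0|t_*|$ and
vanishes outside it. In particular, the constant in \eqref{bound} is sharp.

\subsubsection{What is not proved.}
Theorem \ref{thm1}, like the theorem of Lax and Levermore, gives weak limits and
does not describe the shape of the oscillations. We do not prove pointwise
convergence of $R_\e$ outside the range of theorem \ref{thm4}. For general
$\Sigma$ we do not prove convergence of $\Re\varphi_\e$; theorem \ref{thm1} does
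not need it.

\subsection{Methods.}

\subsubsection{The scheme.}
Our proofs resemble the argument by which Rakhmanov \cite[sections 2.4, 2.5, 3.4]{Ra}
finds the zero distribution of Angelesco Hermite--Pad\'e polynomials. It
develops the method of Stahl \cite{St} and of A.~A.~Gonchar and Rakhmanov
\cite{GR}. The vector problem is reduced to a scalar one in an external field,
and one passes to an arbitrary limit of the normalized logarithm of the
solution. The orthogonality relation is then tested against a function built
from the unknown solution itself. This function is chosen so that the integral
concentrates where the oscillation of the integrand cancels. The equilibrium
conditions follow, and convexity of the energy identifies the limit. Equilibrium
problems of this school have been applied to the focusing Schr\"odinger equation
in one dimension; see \cite{KR}.

Here there are no polynomials, and we use one device but none of the theorems of
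these papers. The scalar problem is an equation of I.~N.~Vekua \cite{Ve}.
Counting measures are replaced by densities bounded by $A$. We use two test
functions. The first (lemma \ref{lem5}) concentrates the integral near the
curves where the solution is in phase with a model solution, and it controls the
argument. The second (lemma \ref{lem8}) is a copy of the solution multiplied by
a weight which creates one sharp maximum. This is Stahl's device, and it
controls the modulus.

\subsubsection{Other sources.}
The proof of lemma \ref{lem5} draws on the comparison argument of
S.~N.~Kruzhkov \cite{Kr}, on oscillating test functions as used in
homogenization (see \cite{Ev89}), and on the monotonicity argument of G.~Minty
\cite{Mi}. The last step in theorem \ref{thm3}(ii) is the usual comparison
argument for eikonal equations \cite{Is}. A convex variational problem for the
complex eikonal equation with $S=0$ was studied by R.~Magnanini and G.~Talenti
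\cite{MT}.

To pass from the direct problem to the Cauchy problem we express $q_\e(x,t)$ by
a single direct transform (lemma \ref{lem4}). This formula follows from the
scattering theory of P.~Perry \cite{Pe} and of A.~Nachman, I.~Regev and
D.~Tataru \cite{NRT}, combined with the pseudoconformal symmetry of \eqref{DS}
\cite{Oz}. An explicit formula plays a similar role in the work of P.~G\'erard
\cite{Ge} on the Benjamin--Ono equation.

\section{Reduction to a scalar equation.}

We use two elementary properties of the Cauchy transform. For
$A\in L^1\cap L^\infty$ the functions $\mc Ch$ with $|h|\le A$ are
equicontinuous and tend to zero at infinity uniformly. Hence weak convergence of
such densities in $L^2$ implies uniform convergence of $\mc Ch$. Secondly,
\begin{equation}\label{zC}
z\,\mc Ch=\frac1\pi\int h+\mc C(zh).
\end{equation}

\subsection{Vekua's equation.}
Consider the real-linear equation
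\begin{equation}\label{Vek}
2\e\db w=Q\bar w.
\end{equation}
The next lemma is known (see \cite{Ve}, \cite{AP}, \cite{Pe}), but its proof is
short.

\begin{lemma}\label{lem2}
Let $Q\in L^1\cap L^\infty$. Each of \eqref{Vek} and \eqref{Dirac} has exactly
one solution which is continuous on the sphere and takes a prescribed value at
infinity. The solution of \eqref{Vek} with $w(\infty)=c$ is
$w_c=c\psi_1+\bar c\,\ol{\psi_2}$. It has no zeros if $c\ne0$, and
$|\psi_2|<|\psi_1|$ everywhere.
\end{lemma}

\begin{proof}
Given a solution with $w(\infty)=c$, put $h=Q\bar w/(2\e w)$ where $w\ne0$ and
$h=0$ elsewhere. Then $we^{-\mc Ch}$ is entire, so $w=ce^{\mc Ch}$. This gives
uniqueness and the absence of zeros. The operator $w\mapsto\mc C(Q\bar w)$ is
compact on continuous functions on the sphere, so existence follows from the
Fredholm alternative.

A pair $(X_1,X_2)$ solves \eqref{Dirac} exactly when $X_1+\ol{X_2}$ and
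$i(X_1-\ol{X_2})$ solve \eqref{Vek}. This proves the assertion on the system and
the formula for $w_c$. Since $w_c\ne0$ for all $|c|=1$, we have
$|\psi_1|\ne|\psi_2|$ at every point. The values at infinity determine the sign.
\end{proof}

Let $Q=Ae^{i\Sigma/\e}$. By the lemma and Liouville's theorem,
\begin{equation}\label{alphae}
\varphi_\e=\tfrac12\mc C\alpha_\e,\qquad \alpha_\e=Q\psi_2/\psi_1,\qquad
|\alpha_\e|\le A.
\end{equation}
For $c=1$ and $c=i$ put $f_{\e,c}=\e\log w_c$, with the principal value at
infinity. Each of these functions satisfies the scalar equation
\begin{equation}\label{scalar}
2\db f=A\exp\frac{i(\Sigma-2\Im f)}\e .
\end{equation}
It differs by the constant $\e\log c$ from the Cauchy transform of a density
bounded by $A/2$. We have $|w_c/(c\psi_1)-1|<1$ and $\psi_1=(w_1-iw_i)/2$.
Therefore, uniformly in $\CC$,
\begin{equation}\label{cmp}
\Im\varphi_\e=\Im f_{\e,c}+O(\e),\qquad
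\Re\varphi_\e=\max(\Re f_{\e,1},\Re f_{\e,i})+O(\e).
\end{equation}

\subsection{Dependence on the spectral parameter.}
Let $(A,S)$ be admissible and $\Sigma=S-2\Im(kz)$. We introduce the moments
$a_{j,\e}(k)=\int z^j\alpha_\e$, $j=0,1$. They are bounded uniformly in $k$ and
$\e$. The next identities are a form of the classical $\db$-equation in $k$; see
\cite{Pe}.

\begin{lemma}\label{lem3}
We have
$$
\db_ka_{0,\e}=\frac\pi2|R_\e|^2,\qquad
\db_ka_{1,\e}=-\frac{\pi\e}2\,\ol{R_\e}\,\partial_kR_\e .
$$
\end{lemma}

\begin{proof}
The map $k\mapsto Q$ is $C^1$ with values in $L^1\cap L^3$. Hence $\psi_1$ and
$\psi_2$ are $C^1$ in $k$ in the uniform norm, and their $k$-derivatives vanish
at $z=\infty$. Put $\mu=\ol{\psi_2}=\mc C(Q\ol{\psi_1})/(2\e)$. By \eqref{zC},
$z\mu\to R/2$ and $\psi_1=1+O(1/z)$ at infinity.

Differentiation of \eqref{Dirac} shows that the pair
$(\e\db_k\psi_1,\ \e\db_k\psi_2+\bar z\psi_2)$ solves \eqref{Dirac}. Its value
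at infinity is $(0,\bar R/2)$. By uniqueness it equals
$\frac12\bar R\,(\ol{\psi_2},\ol{\psi_1})$. Thus
$$
\db_k\varphi_\e=\frac{\bar R}2\,\frac\mu{\psi_1},\qquad
\frac{z\mu}{\psi_1}=\frac R2-\e\,\frac{\partial_k\mu}{\psi_1}.
$$
Applying $\db$ in $z$, we get
$$
\db_k\alpha_\e=\bar R\,\db(\mu/\psi_1),\qquad
z\,\db_k\alpha_\e=-\e\bar R\,\db(\partial_k\mu/\psi_1).
$$
We integrate these equalities. The $k$-derivatives of $\alpha_\e$ are $O(A)$,
since $\psi_2=O(1/z)$, so $\db_k$ commutes with the integrals. The functions
$\mu(1/\psi_1-1)$ and $\partial_k\mu\,(1/\psi_1-1)$ are $o(1/z)$ and have
integrable $\db$-derivatives, so these derivatives have zero integrals. It
remains to note that $\int\db\mu=\pi R/2$.
\end{proof}

\subsection{A formula for the solution of the Cauchy problem.}
For $\e=1$ let $\mc R$ denote the map $q\mapsto R$ in \eqref{R}. Its
linearization at zero is the unitary Fourier transform
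$\mc Fq(k)=\frac1\pi\int e^{-2i\Im(kz)}q$. We use the following results of
\cite{NRT}, stated in our normalization. (The transform $\mc S$ of that paper is
given by $\mc S(q/2)(k)=-\frac i2\ol{\mc Rq(ik)}$.)

\begin{thmA}
Let $\e=1$. The map $\mc R$ extends to a homeomorphism of $L^2$ with
$\|\mc Rq\|_2=\|q\|_2$ and $\mc R^{-1}h=\ol{\mc R\bar h}$. For data in $L^2$,
equation \eqref{DS} has a unique solution in
$C(\R,L^2)\cap L^4(\CC\times\R)$. The function $\mc F^{-1}\mc Rq(t)$ solves the
linear equation $iq_t+2(\partial^2+\db^2)q=0$, and
$\|q(t)-\mc F^{-1}\mc Rq(t)\|_2\to0$ as $t\to\pm\infty$.
\end{thmA}

Uniqueness in this class holds on every time interval \cite{GS}.

\begin{lemma}\label{lem4}
Let $A\in L^1\cap L^\infty$, $\e>0$ and $t\ne0$. The solution of
\eqref{DS}--\eqref{data} is given by
\begin{equation}\label{expl}
\ol{q_\e(x,t)}=\frac1{4|t|}\,r\bigl[Ae^{i\Sigma_{x,t}/\e}\bigr],\qquad
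\Sigma_{x,t}(z)=-S(z)-\frac{\Re(z-x)^2}{4t}.
\end{equation}
\end{lemma}

\begin{proof}
The substitution $q_\e(z,t)=\e q(z,\e t)$ reduces the assertion to $\e=1$. Let
$q_0$ be the initial function. The solution of the linear equation with the same
data is
$$
\ell(x,t)=\frac1{4\pi|t|}\int e^{i\Re(x-\zeta)^2/(4t)}q_0(\zeta)\,dm(\zeta).
$$
The pseudoconformal transformation
$$
\tilde q(z,s)=|s|^{-1}e^{i\Re z^2/(4s)}\,q(z/s,-1/s)
$$
preserves the linear equation, the $L^2$ norm in space and the $L^4$ norm in
space and time. It also preserves \eqref{DS}, because $\mc B$ commutes with real
dilations. Hence, on each of the half-lines $\pm s>0$, the function $\tilde q$
is the restriction of a global solution.

Put $t=-1/s$. As $|s|\to\infty$ we have
$\|\tilde q(s)-\tilde\ell(s)\|_2=\|q(t)-\ell(t)\|_2\to0$. By theorem A the
difference of the linear solutions $\tilde\ell$ and $\mc F^{-1}\mc R\tilde q$
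tends to zero in $L^2$, so they coincide on the half-line. That is,
$\tilde q(s)=\mc R^{-1}\mc F\tilde\ell(s)$.

Let $P(\zeta)=e^{i\Re\zeta^2/(4t)}q_0(\zeta)$. Then
$$
\tilde\ell(z,s)=\frac1{4\pi}\int e^{i\Re(z\zeta)/2}P(\zeta)\,dm(\zeta),
\qquad\text{so that}\quad \mc F\tilde\ell(k)=4P(-4ik).
$$
It follows directly from \eqref{Dirac} that $r[cQ]=c\,r[Q]$ for $|c|=1$, and
that $r[\bar c\,Q(c\,\cdot)]=r[Q]/c$ for $c\ne0$. Hence
$r[4Q(-4i\,\cdot)]=r[Q]/4$, and the inversion formula of theorem A gives
$$
\ol{\tilde q(z,s)}=\tfrac14\,r\bigl[e^{-i\Re(z\zeta)/2}\,\ol{P(\zeta)}\bigr].
$$
Finally, $q(x,t)=|t|^{-1}e^{i\Re x^2/(4t)}\tilde q(-x/t,s)$, which yields
\eqref{expl} for almost every $x$. The right side of \eqref{expl} is continuous
in $x$, and we take it as the representative of the solution.
\end{proof}

\subsection{Constant coefficients.}
The model case is that of a constant $A_0\ge0$ and a real-linear phase
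$\Sigma_0$. Take $\beta_0\in\CC$ with $|\beta_0|>A_0$. Put
$\alpha_0=A_0^2/\beta_0$ and $\gamma_0=A_0/\beta_0$, and let $f^0$ be the
real-linear complex function with
$$
2\db f^0=\alpha_0,\qquad 2\partial f^0-2i\partial\Sigma_0=\beta_0 .
$$
The pair $\bigl(e^{f^0/\e},\,\gamma_0e^{(f^0-i\Sigma_0)/\e}\bigr)$ solves
\eqref{Dirac} with $Q=A_0e^{i\Sigma_0/\e}$. Since $|\gamma_0|<1$, the function
\begin{equation}\label{model}
f^0_\e=f^0+\e\log\Bigl(1+\bar\gamma_0\,e^{i(\Sigma_0-2\Im f^0)/\e}\Bigr)
\end{equation}
solves \eqref{scalar} with the coefficients $A_0,\Sigma_0$. Its first
derivatives are bounded uniformly in $\e$, and $f^0_\e\to f^0$ uniformly.

\section{Proof of theorems \ref{thm1} and \ref{thm2}.}

For real functions let $J(a,b)=i\nabla a\cdot\nabla b$ be their Jacobian. Thus
$J(a,b)=|\partial F|^2-|\db F|^2$ for $F=a+ib$. We use the orthogonality
relation
\begin{equation}\label{ort}
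\int J(a,b)=0 .
\end{equation}
It holds if $\nabla a,\nabla b\in L^2$, and also if $a,b\in H^1_{\rm loc}$ and
one of them has compact support.

\subsection{The basic lemma.}

\begin{lemma}\label{lem5}
Let $(A,\Sigma)$ be admissible and $c\in\{1,i\}$. Every uniform limit $\varphi$
of $f_{\e,c}$ along a sequence $\e\to0$ is an equilibrium potential.
\end{lemma}

\begin{proof}
Write $f_\e=f_{\e,c}$. The derivatives of $f_\e$ converge weakly in $L^2$ to
those of $\varphi$, and $\varphi=\frac12\mc C\alpha$ with $|\alpha|\le A$. Fix a
model solution \eqref{model} and a number $\delta\in(0,1)$. Put
$$
F_\e=U_\e+iH_\e=\Bigl(f_\e-\frac i2\Sigma\Bigr)-\Bigl(f^0_\e-\frac i2\Sigma_0\Bigr).
$$
These functions converge, locally uniformly and weakly in $H^1_{\rm loc}$, to
$F=U+iH=\varphi-f^0-\frac i2(\Sigma-\Sigma_0)$.

The exponentials in the equations \eqref{scalar} for $f_\e$ and $f^0_\e$ have
the ratio $e^{-2iH_\e/\e}$. Hence, almost everywhere on the set where
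$\operatorname{dist}(H_\e/\e,\pi\Z)\le\delta$,
\begin{equation}\label{small}
2|\db F_\e|\le\Theta:=|A-A_0|+\tfrac12|\nabla\Sigma-\nabla\Sigma_0|+2\delta A_0 .
\end{equation}
We choose a test function whose gradient is carried by this set. Let
$\eta\in C^1(\R)$ have a $\pi$-periodic derivative with mean value $1$, such
that $0\le\eta'\le2/\delta$ and $\eta'$ vanishes at distance more than $\delta$
from $\pi\Z$. Put $T_\e=\e\,\eta(H_\e/\e)$. Then $T_\e=H_\e+O(\e)$, and by
\eqref{small}
\begin{equation}\label{sign}
J(U_\e,T_\e)=\eta'(H_\e/\e)\bigl(|\partial F_\e|^2-|\db F_\e|^2\bigr)
\ge-\frac{\Theta^2}{2\delta}
\end{equation}
almost everywhere in the plane.

Let $\chi\ge0$ be smooth and compactly supported. We apply \eqref{ort} to the
pairs $(U_\e,\chi T_\e)$ and $(U,\chi H)$ and obtain
$$
\int\chi J(U_\e,T_\e)=-\int T_\e J(U_\e,\chi)\ \longrightarrow\
-\int HJ(U,\chi)=\int\chi J(U,H).
$$
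So \eqref{sign} gives $J(U,H)\ge-\Theta^2/(2\delta)$ almost everywhere. In the
notation \eqref{ab} this reads
\begin{equation}\label{ineq0}
\bigl|\beta-\beta_0+i\partial(\Sigma-\Sigma_0)\bigr|^2-
\bigl|\alpha-\alpha_0-i\db(\Sigma-\Sigma_0)\bigr|^2\ge-\frac{2\Theta^2}\delta .
\end{equation}

Outside one null set, \eqref{ineq0} holds for a countable dense set of the
parameters $A_0,\nabla\Sigma_0,\beta_0,\delta$. By continuity it then holds for
all their values. Fix a point $z$ outside this set. Take $A_0=A(z)$ and
$\nabla\Sigma_0=\nabla\Sigma(z)$. The right side becomes $-8\delta A(z)^2$, and
we let $\delta\to0$. Thus, at the point $z$,
\begin{equation}\label{ineq}
|\alpha-A^2/\beta_0|\le|\beta-\beta_0|\qquad\text{whenever }|\beta_0|>A .
\end{equation}

If $|\beta|>A$, we take $\beta_0=\beta$ and get $\alpha=A^2/\beta$. Let
$|\beta|\le A$. The case $A=0$ is trivial, since $|\alpha|\le A$. For $A>0$,
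inequality \eqref{ineq} extends to the circle $|\beta_0|=A$, where
$A^2/\beta_0=\bar\beta_0$. So the real affine function
$\beta_0\mapsto|\beta-\beta_0|^2-|\bar\alpha-\beta_0|^2$ is nonnegative on this
circle, and hence in the disc. Its value at $\beta_0=\beta$ is
$-|\bar\alpha-\beta|^2$. Therefore $\alpha=\bar\beta$.
\end{proof}

\subsection{The equilibrium problem. Proof of lemma \ref{lem1}.}
Let $\varphi=u+iv$ be an equilibrium potential, and put
$\xi=\nabla\Sigma-2\nabla v$. By \eqref{ab} we have $\alpha=\nabla u+i\nabla v$
and $\bar\beta=\nabla u-i\nabla v+i\nabla\Sigma$, so that
\begin{equation}\label{pm}
\bar\beta-\alpha=i\xi,\qquad \bar\beta+\alpha=2\nabla u+i\nabla\Sigma .
\end{equation}
By \eqref{eq}, $\xi=0$ exactly where $|\beta|\le A$. Elsewhere $\alpha$ is a
nonnegative multiple of $\bar\beta$, with $|\beta|-|\alpha|=|\xi|$ and
$|\alpha||\beta|=A^2$. Hence
\begin{equation}\label{flux}
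\bar\beta+\alpha=\frac{i\xi}{|\xi|}\sqrt{|\xi|^2+4A^2}\quad\text{if }\xi\ne0,
\qquad |\bar\beta+\alpha|\le2A\quad\text{if }\xi=0 .
\end{equation}

\begin{lemma}\label{lem6}
The imaginary part of an equilibrium potential minimizes $E_\Sigma$, and every
minimizer differs from it by a constant. The moments $\int\alpha$ and
$\int z\alpha$ are the same for all equilibrium densities.
\end{lemma}

\begin{proof}
The energy is finite whenever $\nabla v\in L^2$, because $L(A,s)\le As$. Its
integrand equals
$$
j(\xi)-\tfrac12\,\xi\cdot\nabla\Sigma+\tfrac14|\nabla\Sigma|^2,\qquad
j(\xi)=\frac12\int_0^{|\xi|}\sqrt{y^2+4A^2}\,dy .
$$
The function $j$ is strictly convex in $\xi\in\CC$, and \eqref{flux} says that
$-\frac i2(\bar\beta+\alpha)$ is its subgradient at $\xi$. By \eqref{pm} the
whole integrand has the subgradient $-i\nabla u$. Therefore, for any competitor
$v'$,
$$
E_\Sigma(v')-E_\Sigma(v)\ge2\int J(u,v'-v)=0,
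$$
and the inequality is strict unless $\nabla v'=\nabla v$ almost everywhere.

It follows that two equilibrium potentials have the same imaginary part. So the
difference $\alpha-\alpha'$ of their densities is the gradient of a real
function. Hence $\int i(\alpha-\alpha')\cdot\nabla\chi=0$ for smooth real $\chi$
with compact support. Since $(1+|z|)A\in L^1$, a cutoff extends this equality to
real polynomials $\chi$ of degree at most two. Taking $\chi=\Re(cz^{l+1})$ with
$c\in\CC$ and $l=0,1$, we obtain $\int z^l(\alpha-\alpha')=0$.
\end{proof}

The family $f_{\e,1}$ is relatively compact, so an equilibrium potential exists
by lemma \ref{lem5}. Together with lemma \ref{lem6} this proves lemma
\ref{lem1}.

We also need the behavior of equilibrium densities in a strong field.

\begin{lemma}\label{lem7}
Let $(A,S)$ be admissible. Let $P_n$ be real polynomials of degree at most two
with $|\nabla P_n|\to\infty$ in measure on compact sets, and let $\alpha_n$ be
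equilibrium densities for $(A,S+P_n)$. Then $-2i\alpha_n\partial P_n\to A^2$ in
$L^1$ and in $L^3_{\rm loc}$.
\end{lemma}

\begin{proof}
The functions $\mc B\alpha_n$ are bounded in $L^2$, so $|\beta_n|\to\infty$
locally in measure. By \eqref{eq} and dominated convergence, $\alpha_n\to0$ and
$\alpha_n\beta_n=\min(A,|\beta_n|)^2\to A^2$ in every $L^p$, $1\le p<\infty$.
Now
$$
-2i\alpha_n\partial P_n=\alpha_n\beta_n-\alpha_n\mc B\alpha_n+2i\alpha_n\partial S .
$$
The second term tends to zero in $L^1\cap L^3$ by H\"older's inequality. The
third is dominated by $A|\nabla S|$, which is integrable and locally bounded.
\end{proof}

\subsection{Proof of theorem \ref{thm2}.}

(i) Compactness follows from \eqref{alphae}. Let $\varphi_\e\to\varphi$ along a
sequence. Passing to a subsequence, we may assume that $f_{\e,c}\to f_c$ for
$c=1,i$. Both limits are equilibrium potentials by lemma \ref{lem5}, and their
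imaginary part is $v_\Sigma$ by lemma \ref{lem6}. By \eqref{cmp},
$\Im\varphi=v_\Sigma$, and at each point $\varphi$ equals $f_1$ or $f_i$. The
derivatives of $\varphi$ and $f_c$ agree almost everywhere on the set
$\{\varphi=f_c\}$. So $\varphi$ satisfies \eqref{eq}.

\smallskip
(ii) Let $\Sigma=S-2\Im(kz)$. By part (i) and lemma \ref{lem6}, the moments
$a_{j,\e}(k)$ converge for every $k$ to the moments $a_j(k)$ of an equilibrium
density. The convergence is bounded. By lemma \ref{lem3},
\begin{equation}\label{limR}
|R_\e|^2\to\frac2\pi\,\db_ka_0
\end{equation}
in the sense of distributions, and the limit is a positive measure.

Lemma \ref{lem7} with $P=-2\Im(kz)$ gives $2ka_0(k)\to\int A^2$ as $k\to\infty$.
Let $\chi$ be a smooth cutoff, $0\le\chi\le1$, equal to $1$ in the unit disc,
and let $\chi_N=\chi(\cdot/N)$. The mass of the limit measure is
$$
\lim_{N\to\infty}\Bigl(-\frac2\pi\int a_0\,\db\chi_N\Bigr)=\int A^2 .
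$$
By theorem A and scaling, $\int|R_\e|^2=\int A^2$ as well. So no mass escapes,
and \eqref{limR} holds weakly.

It remains to prove that $\partial_k\mc E=a_0$, where
$\mc E(k)=\mc E[S-2\Im(kz)]$. This function is Lipschitz, because $L(A,s)$ is
$A$-Lipschitz in $s$. Fix $k$ and an equilibrium potential $u+iv$ with density
$\alpha$. For $\kappa\in\CC$ put $\lambda=-2\Im(\kappa z)$, and use
$v+\frac12\chi_N\lambda$ as a competitor at the point $k+\kappa$. This gives
$$
\mc E(k+\kappa)-\mc E(k)\le\int\nabla v\cdot\nabla(\chi_N\lambda)
+\frac14\int|\nabla(\chi_N\lambda)|^2
+\int A\,|\nabla\lambda-\nabla(\chi_N\lambda)| .
$$
In the first integral we may replace $\nabla v=-i\alpha+i\nabla u$ by $-i\alpha$,
in view of \eqref{ort}. Also
$(-i\alpha)\cdot\nabla\lambda=2\Re(\kappa\alpha)$, and
$|\nabla(\chi_N\lambda)|\le C|\kappa|$ with $C$ independent of $N$. Hence
$$
\mc E(k+\kappa)-\mc E(k)\le2\Re\bigl(\kappa a_0(k)\bigr)+C_N|\kappa|^2
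+C'|\kappa|\int_{|z|>N}A .
$$
Since $N$ is arbitrary, the left side is at most
$2\Re(\kappa a_0(k))+o(|\kappa|)$. So $\partial_k\mc E=a_0$ at every point where
$\mc E$ is differentiable, hence almost everywhere and as distributions. The
limit in \eqref{limR} is therefore $\frac1{2\pi}\Delta_k\mc E$. \qed

\subsection{Proof of theorem \ref{thm1}.}
Fix $t\ne0$ and put $k=-ix/(4t)$. The phase in \eqref{expl} is
$$
\Sigma_{x,t}=S_t-2\Im(kz)-\frac{\Re x^2}{4t},\qquad
S_t=-S-\frac{\Re z^2}{4t}.
$$
Let $R_\e$ be the reflection coefficient of the admissible pair $(A,S_t)$. By
lemma \ref{lem4},
$$
\ol{q_\e(x,t)}=\frac1{4|t|}\,e^{-i\Re x^2/(4t\e)}R_\e(k),\qquad
|q_\e|^2\,dm(x)=|R_\e|^2\,dm(k).
$$
The energy $\mc E[\Sigma]$ does not change if we add a constant to $\Sigma$ or
change its sign. The Laplacian of a function, regarded as a measure, is
invariant under the map $x\mapsto k$. Thus theorem \ref{thm2}(ii) gives
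\eqref{rho} and the value of the mass. The mean field
$g_\e=-\mc B(|q_\e|^2)$ converges because the Beurling transform of a test
function is bounded and continuous.

Let $M_{j,\e}(x,t)=\int(z-x)^j\alpha_\e(z)\,dm(z)$, $j=0,1$, where $\alpha_\e$
corresponds to the phase $\Sigma_{x,t}$. Adding a constant to the phase does not
change $\alpha_\e$, and $\db_x=\frac i{4t}\db_k$. So lemma \ref{lem3} becomes
\begin{equation}\label{M}
|q_\e|^2=\frac1{2\pi it}\,\db_xM_{0,\e},\qquad
\e\,q_\e\,\partial_x\bar q_\e=\frac1{8\pi t^2}\,\db_xM_{1,\e}.
\end{equation}
The functions $M_{j,\e}$ converge pointwise and locally boundedly to the moments
$M_j$ of an equilibrium density $\alpha$. Hence $\e\bar q_\e\nabla q_\e$
converges in the sense of distributions.

Next, we have
$$
\frac{M_0(x,t)}{2\pi it}=\mc C\bigl(-2i\alpha\,\partial P\bigr)(x),\qquad
P(z)=-\frac{\Re(z-x)^2}{4t}.
$$
Apply lemma \ref{lem7} to the pair $(A,-S)$, along any sequence $t_n\to0$ with
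$x_n$ bounded. It shows that $M_0/(2\pi it)\to\mc C(A^2)$ locally uniformly as
$t\to0$. By \eqref{M}, $\rho_t\to A^2dm$ as distributions. The masses are equal,
so the convergence is weak.

Finally, let $A$ vanish outside a disc of radius $d$. Outside this disc the
function $\ol{\psi_2}/\psi_1$ is holomorphic, its modulus is less than $1$, and
$z\ol{\psi_2}/\psi_1\to r/2$ at infinity. The Schwarz lemma gives $|r|\le2d$,
and \eqref{bound} follows from \eqref{expl}. \qed

\section{The eikonal equation.}

\subsection{A sharp maximum.}
On the set where $\xi=0$ the energy does not determine the real part of the
limit. The following lemma supplies the missing information.

\begin{lemma}\label{lem8}
Let $\Sigma\in C^1$, and let $u+iv$ be a limit of $\varphi_\e$ along a sequence
$\e\to0$. Let $\theta$ be a real $C^1$ function such that $u-\theta$ has a local
maximum at a point $z_0$ where $A$ is continuous. Then
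$$
\bigl|\nabla\theta(z_0)+\tfrac i2\nabla\Sigma(z_0)\bigr|\ge A(z_0).
$$
\end{lemma}

\begin{proof}
Pass to a subsequence along which $\Re f_{\e,c}\to u_c$ for $c=1,i$. By
\eqref{cmp}, $u=\max(u_1,u_i)$. Choose $c$ with $u_c(z_0)=u(z_0)$. After adding
$|z-z_0|^2$ and a constant to $\theta$, we have $u_c-\theta=0$ at $z_0$ and
$u_c-\theta<0$ at the other points of a small closed disc $D$ centered at $z_0$.

Put $\omega=\nabla\theta+\frac i2\nabla\Sigma$ and suppose that the assertion
fails. Shrinking $D$, we may assume that $A-|\omega|\ge b>0$ in $D$. By
\eqref{Vek} the function $V=w_c\exp\bigl(-(\theta+\frac i2\Sigma)/\e\bigr)$
satisfies
$$
2\e\db V=A\bar V-\omega V .
$$
Let $\chi\ge0$ be smooth, supported in $D$ and equal to $1$ near $z_0$. Testing
the equation against $\chi V$ gives
$$
\int\chi\bigl(A|V|^2-\omega V^2\bigr)+\e\int V^2\,\db\chi=0 .
$$
The real part of the first integral is at least $b\int\chi|V|^2$. Since
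$\e\log|V|\to u_c-\theta$ uniformly in $D$, we have
$\bigl(\int\chi|V|^2\bigr)^\e\to1$. The second integral is taken over a compact
set on which $u_c-\theta<0$, so it is $O(e^{-b'/\e})$ for some $b'>0$. For small
$\e$ the two terms cannot cancel, which is a contradiction.
\end{proof}

\subsection{Proof of theorem \ref{thm3}.}
Let $\varphi=u+iv$ be a limit of $\varphi_\e$.

(i) Since $\nabla u\in L^3$, the function $u$ is differentiable almost
everywhere. At such a point there is a $C^1$ function $\theta$ with the same
gradient for which $u-\theta$ has a local maximum
\cite[sections 5.8 and 10.1]{Ev}. By lemma \ref{lem8} and \eqref{pm},
$|\bar\beta+\alpha|\ge2A$ almost everywhere. As $|\alpha|\le A$, this gives
$|\beta|\ge A$. Then \eqref{eq} reduces to \eqref{eik}.

\smallskip
(ii) Let $u'+iv$ be any equilibrium potential, with the functions
$\alpha',\beta'$ as in \eqref{ab}. It suffices to prove that $u\le u'$, since
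then all limits of $\varphi_\e$ coincide.

Suppose that $W=u-u'$ has a positive maximum $M$. This function vanishes at
infinity, and $\nabla W=\alpha-\alpha'$ vanishes outside $G$. If $G$ is a Jordan
domain, it follows that $W=0$ outside $G$. In both cases the open set
$O=\{W>M/3\}$ is relatively compact in $G$.

Since $\Sigma$ is harmonic, there is a real function $\Sigma^*$ with
$\nabla\Sigma^*=i\nabla\Sigma$. Put $U'=u'+\frac12\Sigma^*$ and
$H=v-\frac12\Sigma$. By \eqref{pm},
$$
\nabla U'=\tfrac12(\bar\beta'+\alpha'),\qquad \nabla H=-\tfrac12\xi,\qquad
4J(U',H)=|\beta'|^2-|\alpha'|^2 .
$$
The last function is nonnegative, and it is positive exactly where $\xi\ne0$.

On the set $\{\xi\ne0\}$ formulas \eqref{pm} and \eqref{flux} give
$\nabla u=\nabla u'$. Thus $|\nabla W||\nabla H|=0$ almost everywhere. Let
$W_1=\max(W-M/3,0)$. Applying \eqref{ort} to the pair $(W_1U',H)$, we get
$$
\int W_1\,J(U',H)=-\int U'J(W_1,H)=0 .
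$$
Hence $\xi=0$ almost everywhere in $O$. By \eqref{flux}, $|\nabla U'|\le A$
almost everywhere in $O$.

Consider the compact set $K=\{W\ge M/2\}\subset O$. The function $A$ is positive
and continuous in $O$. Mollifying $(1-\delta)U'$ with a small $\delta>0$, we
obtain a smooth function $\tilde U$ such that $|\nabla\tilde U|<A$ and
$|\tilde U-U'|<M/8$ on $K$. Put $\theta=\tilde U-\frac12\Sigma^*$. On $K$ the
function $u-\theta$ differs from $W$ by less than $M/8$. So it attains its
maximum over $K$ at a point where $W>3M/4$, and this is an interior point of
$K$. There we have $|\nabla\theta+\frac i2\nabla\Sigma|=|\nabla\tilde U|<A$,
which contradicts lemma \ref{lem8}. \qed

\subsection{Proof of theorem \ref{thm4}.}
The function $\gamma$ and its first and second derivatives decrease rapidly, and
$\sup|\gamma|<\kappa$ for some $\kappa<1$. Choose conjugate exponents $p>2>p'$
so close to $2$ that $\kappa\|\mc B\|<1$ both in $L^p$ and in $L^{p'}$. Let
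$Y=L^p\cap L^{p'}$. The operator $\mc C$ maps $Y$ boundedly into the continuous
functions vanishing at infinity.

The equation $h+\gamma^2\mc Bh=-\gamma\,\partial\gamma$ has a solution $h\in Y$,
given by the Neumann series. Taking difference quotients, we see that the first
derivatives of $h$ belong to $Y$. Put $\sigma=\mc Ch$. This function solves the
equation in the theorem. Its first and second derivatives belong to $Y$, so the
first derivatives are bounded. Define
$$
b=-\frac{2\,\partial(\gamma e^\sigma)}\beta,\qquad
\psi_1^0=e^{\varphi/\e}e^\sigma,\qquad
\psi_2^0=e^{(\varphi-i\Sigma)/\e}(\gamma e^\sigma+\e b).
$$
Here $b$ decreases rapidly and $(1+|z|)\,\partial b\in Y\cap L^1$. From
\eqref{eik} and the equation for $\sigma$ we obtain
$$
2\e\db\psi_1^0=Q\psi_2^0,\qquad
2\e\partial\psi_2^0=\bar Q\psi_1^0+2\e^2e^{(\varphi-i\Sigma)/\e}\,\partial b .
$$
Consequently $w=\Omega\psi_1^0+\bar\Omega\,\ol{\psi_2^0}$ solves \eqref{Vek} if
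\begin{equation}\label{Bel}
\db\Omega+\nu\,\ol{\partial\Omega}+\e\tau\,\bar\Omega=0,\qquad
\nu=\frac{\ol{\psi_2^0}}{\psi_1^0},\qquad
\tau=\frac{\ol{e^{(\varphi-i\Sigma)/\e}\,\partial b}}{\psi_1^0}.
\end{equation}
The moduli $|\nu|=|\gamma+\e be^{-\sigma}|$ and $|\tau|=|e^{-\sigma}\partial b|$
contain no large exponentials, and $|\nu|\le\kappa$ for small $\e$.

For $c=1,i$ we look for a solution $\Omega_c=c+\mc Ch_c$. Equation \eqref{Bel}
becomes
$$
h_c+\nu\,\ol{\mc Bh_c}+\e\tau\,\ol{\mc Ch_c}=-\e\bar c\,\tau .
$$
For small $\e$ the Neumann series gives a solution with $\|h_c\|_Y=O(\e)$. The
equation then shows that $\|h_c\|_1=O(\e)$ and $zh_c\in Y$. The resulting
function $w$ tends to $c$ at infinity, so it equals $w_c$ by lemma \ref{lem2}.

We have $\Omega_c=c+O(\e)$ uniformly, $\psi_1=(w_1-iw_i)/2$ and
$\ol{\psi_2}=(w_1+iw_i)/2$. This gives the asymptotics of $\psi_1$ and $\psi_2$.
Further, $2\ol{\psi_2}$ differs from $\psi_1^0\,\mc C(h_1+ih_i)$ by a rapidly
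decreasing function. By \eqref{zC},
$$
r=\lim_{z\to\infty}2z\,\ol{\psi_2}=\frac1\pi\int(h_1+ih_i)=O(\e).
$$
The theorem is proved. \qed

\end{document}
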